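\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}

\title[A converse to the Fujita--Liu bound]{A converse to the Fujita--Liu volume bound
for Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\DIV}{\operatorname{div}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Nklt}{\operatorname{Nklt}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
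\newcommand{\sG}{\mathcal{G}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
The anti-canonical volume of a K-semistable $\Q$-Fano variety is less than $e$ times
each of its local volumes. We prove a converse, up to an absolute constant, for
complete intersections with arbitrary isolated log terminal singularities whose index is
at most $1/50$ of the dimension.
\end{abstract}

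\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro_section}

All varieties in this article are defined over $\C$. Let $X$ be a
\emph{$\Q$-Fano variety} of dimension $n$, that is, a klt projective variety
with $-K_X$ ample. By the valuative criterion of Fujita \cite{fjt19} and Li \cite{li17},
in the form given in \cite{FO, BJ}, $X$ is K-semistable (resp.\ uniformly K-stable)
exactly when its stability threshold satisfies $\delta(X)\geq 1$ (resp.\ $\delta(X)>1$).
The threshold is an infimum over all prime divisors over $X$, and it is hard to bound
from below. Divisors over a closed point $x\in X$ give the upper bound
\begin{equation}\label{FL_eq}
\delta(X)^n\cdot(-K_X)^n\leq\Bigl(1+\frac{1}{n}\Bigr)^n\hvol(x, X),
\end{equation}
where $\hvol(x, X)$ is the local volume of \cite{li18}. For K-semistable $X$, the
resulting bound on $(-K_X)^n$ is due to Fujita \cite{fjt18} when $x$ is smooth and to Liu
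\cite{liu} in general. The form \eqref{FL_eq} is \cite[Theorem D]{BJ}. Bounds of this
kind are the main tool for excluding singularities from K-moduli spaces
(see \cite{OSS, SS, LX}).

We ask whether this local obstruction is essentially the only one. In general it is not.
The product of the Hirzebruch surface $\mathbb{F}_1$ and a smooth hypersurface of
degree $n-1$ in $\pr^{n-1}$ is K-unstable, although all of its local volumes equal $n^n$
and its anti-canonical volume is $4n(n-1)^2$. We show that, for complete intersections
of small index with isolated singularities, the local volumes do decide K-stability up
to a factor independent of the dimension, the codimension and the degrees.

\begin{definition}\label{intro_dfn}
\begin{enumerate}
\item
Let $X$ be a $\Q$-Fano variety of dimension $n\geq 2$, and let $H$ be a very ample
divisor with $-K_X\sim_\Q rH$. For a prime divisor $F$ over $X$, let $A_X(F)$ be its log
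discrepancy. We set
\[
S(F):=\frac{1}{H^n}\int_0^\infty\vol(H-uF)\,du,\qquad
\delta(X, H):=\inf_F\frac{A_X(F)}{S(F)}.
\]
Thus $\delta(X)=\delta(X, H)/r$, and the invariant $\beta(F)$ of \cite{fjt19} equals
$(-K_X)^n(A_X(F)-rS(F))$.
\item
We set $\hvol(X):=\inf_x\hvol(x, X)$, where $x$ runs over the closed points, and
\[
\nu(x):=\biggl(\frac{\hvol(x, X)}{H^n}\biggr)^{1/n},\qquad
\nu(X):=\biggl(\frac{\hvol(X)}{H^n}\biggr)^{1/n}.
\]
\item
A \emph{Fano complete intersection} is an $n$-dimensional klt complete intersection
$X\subset\pr^N$ of hypersurfaces of degrees $d_1,\dots,d_{N-n}$ whose \emph{index}
$r:=N+1-\sum_jd_j$ is positive. In this case $H$ is the hyperplane class.
\end{enumerate}
\end{definition}

\begin{thm}[Main Theorem]\label{mainthm}
Let $X$ be a Fano complete intersection of dimension $n$ and index $r$ with isolated
singularities. Assume that $n\geq 50r$.
\begin{enumerate}
\item\label{mainthm1}
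If $\hvol(X)\geq e^{75}\cdot(-K_X)^n$, then $X$ is uniformly K-stable.
\item\label{mainthm2}
If $X$ is not uniformly K-stable, then
\[
e^{-75}\cdot\hvol(X)<\delta(X)^n\cdot(-K_X)^n<e\cdot\hvol(X).
\]
\end{enumerate}
\end{thm}

By \eqref{FL_eq}, $X$ is K-unstable if $\hvol(X)\leq e^{-1}(-K_X)^n$. Hence the ratio
$\hvol(X)/(-K_X)^n$ decides K-stability unless it lies in the fixed interval
$(e^{-1}, e^{75})$. For comparison, this ratio is at least $(n/2r)^n$ when $X$ is smooth.
Nothing is assumed about the type, the multiplicity or the number of the singular points.

Theorem \ref{mainthm} follows from a two-sided estimate which holds for every index.

\begin{thm}\label{delta_thm}
Let $X$ be a Fano complete intersection of dimension $n\geq 50$ and index $r$ with
isolated singularities. Set $\ell:=\lfloor n/25\rfloor$ and $r':=\min\{r-1, \ell\}$. Then
\[
\frac{1}{\nu(X)}\leq\frac{n+1}{n\cdot\delta(X, H)}\leq
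\frac{1}{\nu(X)}+\frac{1}{\ell}\Bigl(1-\frac{r'}{\nu(X)}\Bigr).
\]
\end{thm}

The left inequality is just \eqref{FL_eq}. Both inequalities are equalities for cones of
small index (see Example \ref{cone_ex}). We record two consequences.

\begin{corollary}\label{vol_cor}
In the setting of Theorem \ref{delta_thm}, the following hold.
\begin{enumerate}
\item\label{vol_cor1}
The ratio $\delta(X, H)/\nu(X)$ tends to $1$ along any sequence of such varieties with
$n\to\infty$ and $\nu(X)/n\to 0$.
\item\label{vol_cor2}
Every closed point $x\in X$ satisfies $\hvol(x, X)\geq (r')^n\deg X$. This is sharp
when $2\leq r\leq\ell+1$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{ord_cor}
Let $X$ be a Fano complete intersection of index $r$ and dimension $n\geq 100r$.
Assume that $X$ has isolated singularities, and that the tangent cone at each singular
point is the cone over a smooth Fano complete intersection of index at least $3r$.
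Then $X$ is uniformly K-stable.
\end{corollary}

\begin{remark}\label{history_rmk}
\begin{enumerate}
\item
It is conjectured that every smooth Fano complete intersection other than a linear space
or a quadric is K-stable (see \cite{CDD}, and \cite{XZ} for hypersurfaces).
We do not prove this conjecture. Our method gives no K-stability statement for large
index, and the constants $50$ and $e^{75}$ are far from optimal.
\item
Among the results on the smooth case, Zhuang \cite{zhuang} treated index one when the
dimension is at least ten times the codimension. Abban and Zhuang \cite{AZ1, AZ2}
treated hypersurfaces of index two and those with $n\geq r^3$. K.~Liu and H.~Xu
\cite{LiuXu} treated quartics and hypersurfaces of degree $d\geq 5$ with $n\leq 2d$.
General complete intersections are treated in \cite{CDD}.
\item
The closest earlier work on the singular case is that of Y.~Liu and Zhuang \cite{LZ}.
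They proved K-stability for complete intersections of index one and large dimension,
under conditions on the codimension and on the singularities. Theorem \ref{mainthm}
instead uses the invariant which appears in the necessary condition \eqref{FL_eq}.
\end{enumerate}
\end{remark}

The proof has two parts. The first is valid for any $\Q$-Fano variety as in
Definition \ref{intro_dfn}. Suppose that the stability threshold is large along all
positive-dimensional subvarieties through $x$. Then a large multiple of a basis type
divisor is klt near $x$, except possibly at $x$ itself, and Nadel vanishing controls its
multiplier ideal. This use of Nadel vanishing is due to Zhuang \cite{zhuang} and is also
used in \cite{LZ}, where the \emph{colength} of the ideal is estimated. We estimate the
\emph{degree of its generators} instead. By B\'ezout's theorem, this bounds the
multiplicity without losing a factor exponential in $n$.

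The second part shows that the threshold is at least $(n+1)/25$ along the smooth locus
of a Fano complete intersection with isolated singularities. It rests on a Lefschetz type
property of non-klt centers. This property plays the role of the multiplicity bounds of
Pukhlikov and Suzuki (see \cite{suzuki}), and it does not involve the codimension of $X$.
We combine it with the idea of Abban and Zhuang \cite{AZ1} of choosing a basis compatible
with two filtrations.

Section \ref{prelim_section} collects the known results which we use.
Section \ref{point_section} contains the first part of the proof, and
Sections \ref{lef_section} and \ref{smooth_section} contain the second.
The statements above are deduced in Section \ref{proof_section}.

An effective $\Q$-divisor $\Delta$ is said to have \emph{degree} $\mu$ if
$\Delta\sim_\Q\mu H$. The center of a prime divisor over $X$ is regarded as a closed
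subvariety of $X$. For singularities of pairs we follow \cite{KoMo}.

\section{Preliminaries}\label{prelim_section}

\subsection{Basis type divisors}\label{basis_section}

Let $X$ and $H$ be as in Definition \ref{intro_dfn} (1). Set
$R_m:=H^0(X, mH)$, $N_m:=\dim R_m$ and $R:=\bigoplus_{m\geq 0}R_m$. For a prime
divisor $F$ over $X$, let $S_m(F)$ be the maximum of
\[
\frac{1}{mN_m}\sum_{i=1}^{N_m}\ord_F(g_i)
\]
over all bases $g_1,\dots,g_{N_m}$ of $R_m$. The maximum is attained by any basis
compatible with the filtration given by $\ord_F$. We use the following.

\begin{thm}[{\cite[\S 3 and Theorem B]{BJ}}]\label{BJ_thm}
\begin{enumerate}
\item
We have $\lim_{m\to\infty}S_m(F)=S(F)$ for every $F$.
\item
For any $\varepsilon>0$, there exists $m_0$ such that $S_m(F)\leq(1+\varepsilon)S(F)$
for all $m\geq m_0$ and all $F$.
\item
$X$ is uniformly K-stable if and only if $\delta(X)>1$.
\end{enumerate}
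\end{thm}

\begin{lemma}\label{basis_lem}
Let $x_0,\dots,x_n\in R_1$ have no common zero on $X$. Fix $0\leq b\leq n$ and set
$\fb:=(x_0,\dots,x_b)\subset R$. For any prime divisor $F$ over $X$ and any
$\varepsilon>0$, there exist integers $M>0$, $j\geq 0$ and a nonzero
$g\in R_M\cap\fb^j$ such that $D:=\frac{1}{M}\DIV(g)$ satisfies:
\begin{enumerate}
\item\label{basis1}
$\ord_F(D)\geq(1-\varepsilon)S(F)$,
\item\label{basis2}
$\ord_G(D)\leq(1+\varepsilon)S(G)$ for every prime divisor $G$ over $X$,
\item\label{basis3}
$j/M\geq(b+1)/(n+1)-\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Kawamata--Viehweg vanishing and Serre duality, $H^i(X, mH)=0$ for $0<i<n$ and all
$m\in\Z$. Hence $R$ is Cohen--Macaulay, so it is a finite free graded module over
$\C[x_0,\dots,x_n]$. Multiplying homogeneous free generators by monomials, we get a
basis of $R_m$. By symmetry, each $x_i$ occurs in this basis with average exponent
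$m/(n+1)+O(1)$. So the average $\fb$-adic order of this basis is at least
$m(b+1)/(n+1)+O(1)$. The same bound holds for any basis compatible with the filtration
$\{R_m\cap\fb^j\}_j$, since such a basis maximizes the average order.

Any two filtrations of a finite-dimensional vector space have a common compatible
basis. Take a basis of $R_m$ compatible with both the $\fb$-adic filtration and
$\ord_F$. Let $g$ be the product of its members, let $j$ be the sum of their $\fb$-adic
orders, and set $M:=mN_m$. For $m\gg 0$, \eqref{basis3} holds by the above, and
\eqref{basis1} and \eqref{basis2} hold by Theorem \ref{BJ_thm}.
\end{proof}

\subsection{Multiplier ideals}\label{mult_section}

Let $X$ be a klt projective variety and let $\Delta$ be an effective $\Q$-Cartier
$\Q$-divisor. The multiplier ideal $\sJ=\sJ(X, \Delta)$ consists of the local functions
$f$ with $\ord_F(f)>\ord_F(\Delta)-A_X(F)$ for all $F$. Its zero set is the non-klt locus
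$\Nklt(X, \Delta)$. If $x$ is a closed point in the center of $F$, then
$\ord_F(\sJ)\leq A_X(F)/\lct_x(\sJ)$. Hence
\begin{equation}\label{mult_eq}
\ord_F(\Delta)\leq A_X(F)\Bigl(1+\frac{1}{\lct_x(\sJ)}\Bigr),
\end{equation}
where $\lct_x(\sJ)=\infty$ if $\sJ_x=\sO_{X, x}$.

Nadel vanishing \cite[Theorem 9.4.17]{L2} says that $H^i(X, \sJ\otimes\sO_X(L))=0$ for
$i>0$ whenever $L$ is Cartier and $L-K_X-\Delta$ is ample.

\begin{lemma}\label{nadel_lem}
Let $X\subset\pr^N$ be a klt complete intersection of dimension $n\geq 1$ with
$\omega_X\simeq\sO_X(-r)$, where $r\in\Z$ is arbitrary. Let $\Delta$ have degree $\mu$,
and let $W$ be the subscheme defined by $\sJ(X, \Delta)$. For any integer $j>\mu-r$, the
map $H^0(\pr^N, \sO(j))\to H^0(W, \sO_W(j))$ is surjective, and
$H^i(W, \sO_W(j))=0$ for $0<i<n$.
\end{lemma}

\begin{proof}
Since $X$ is a complete intersection, $H^0(\pr^N, \sO(j))\to H^0(X, \sO_X(j))$ is
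surjective and $H^i(X, \sO_X(j))=0$ for $0<i<n$. Now apply Nadel vanishing.
\end{proof}

\subsection{Local volumes}\label{vol_section}

Let $x$ be a closed point of a $q$-dimensional klt variety $Y$. By
\cite[Theorem 27]{liu},
\[
\hvol(x, Y)=\inf_\fa\,\lct_x(\fa)^q\cdot\mult(\fa),
\]
where $\fa$ runs over the $\fm_x$-primary ideals and $\mult$ is the Hilbert--Samuel
multiplicity. If $x$ is smooth, then $\hvol(x, Y)=q^q$ by \cite{dFEM}.

\begin{lemma}\label{bezout_lem}
Let $Y$ be a projective variety of dimension $q$ with a very ample divisor $H$, and let
$x\in Y$ be a closed point at which $Y$ is klt. If an $\fm_x$-primary ideal
$\fa\subset\sO_{Y, x}$ is generated by global sections of $tH$, then
\[
\frac{1}{\lct_x(\fa)}\leq t\cdot\biggl(\frac{H^q}{\hvol(x, Y)}\biggr)^{1/q}.
\]
\end{lemma}

\begin{proof}
Take $q$ general linear combinations of the generating sections. They have $x$ as an
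isolated common zero, and their intersection multiplicity at $x$ is at least
$\mult(\fa)$. Since $tH$ is globally generated, the rest of their common zero locus
contributes nonnegatively to $(tH)^q$ (see \cite[\S 12.2]{fulton}). Thus
$\mult(\fa)\leq t^qH^q$.
\end{proof}

\section{Divisors over a closed point}\label{point_section}

In this section $X$ need not be a complete intersection.

\begin{thm}\label{point_thm}
Let $X$, $H$ and $r$ be as in Definition \ref{intro_dfn} $(1)$, and let $x\in X$ be a
closed point. Take $\ell\in\Q_{>0}$ with $\ell-r\in\Z$, and set
$t:=\max\{\ell-r+1, 0\}$. Assume that
\[
A_X(G)\geq\frac{n+1}{n}\cdot\ell\cdot S(G)
\]
for every prime divisor $G$ over $X$ whose center has positive dimension and contains
$x$. Then every prime divisor $F$ over $X$ with center $x$ satisfies
\[
\frac{n+1}{n}\cdot\ell\cdot S(F)\leq A_X(F)\Bigl(1+\frac{t}{\nu(x)}\Bigr).
\]
\end{thm}

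\begin{proof}
Take a rational number $0<\mu<\ell(n+1)/n$. Take $\varepsilon>0$ so small that
\[
(1+\varepsilon)\mu<\frac{n+1}{n}\ell,\qquad
\mu\Bigl(\frac{n}{n+1}+\varepsilon\Bigr)<\ell.
\]
Choose $x_0,\dots,x_n\in R_1$ without common zero and with $x_0(x)\neq 0$. Apply
Lemma \ref{basis_lem} with $b=0$, and set
\[
\Delta:=\mu\Bigl(D-\frac{j}{M}\DIV(x_0)\Bigr),\qquad\sJ:=\sJ(X, \Delta).
\]
Then $\Delta$ is effective, its degree is less than $\ell$, and
$\ord_F(\Delta)\geq(1-\varepsilon)\mu S(F)$. By the assumption and
Lemma \ref{basis_lem} \eqref{basis2}, no positive-dimensional component of
$\Nklt(X, \Delta)$ contains $x$. So $\sJ_x$ is either $\sO_{X, x}$ or $\fm_x$-primary.

\begin{claim}\label{gen_claim}
If $\sJ_x\neq\sO_{X, x}$, then $\ell\geq r$ and $\sJ_x$ is generated by global sections
of $tH$.
\end{claim}

\begin{proof}[Proof of Claim \ref{gen_claim}]
Trivialize $\sO_X(H)$ near $x$ by $x_0$. For $m\in\Z$, let $U_m\subset\sO_{X, x}$ be the
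image of $H^0(X, mH)$. The divisor $(\ell-r)H-K_X-\Delta$ is ample, and $x$ is an
isolated point of the zero set of $\sJ$. Hence Nadel vanishing gives
\[
U_{\ell-r}+\sJ_x=\sO_{X, x}.
\]
In particular $\ell\geq r$, so $t=\ell-r+1$. Since $H$ is very ample, there are
generators $z_1,\dots,z_s\in U_1$ of $\fm_x$. Take any $f\in\sJ_x$ and write
$f=\sum_iz_ia_i$ with $a_i\in\sO_{X, x}$. Choose $u_i\in U_{\ell-r}$ with
$a_i-u_i\in\sJ_x$. Then $f':=\sum_iz_iu_i$ lies in $U_t$, and $f-f'\in\fm_x\sJ_x$. Thus
$\sJ_x=(U_t\cap\sJ_x)+\fm_x\sJ_x$, and Nakayama's lemma applies.
\end{proof}

By Claim \ref{gen_claim} and Lemma \ref{bezout_lem}, we have
$1/\lct_x(\sJ)\leq t/\nu(x)$ in either case. Now \eqref{mult_eq} gives
\[
(1-\varepsilon)\mu S(F)\leq A_X(F)\Bigl(1+\frac{t}{\nu(x)}\Bigr).
\]
Let $\varepsilon\to 0$, and then let $\mu\to\ell(n+1)/n$.
\end{proof}

\section{Centers of large dimension}\label{lef_section}

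We begin with a statement on smooth complete intersections which need not be Fano.
The complex in its proof is the one commonly used to prove vanishing theorems for
twisted differential forms on complete intersections.

\begin{proposition}\label{center_prop}
Let $Y\subset\pr^N$ be a smooth complete intersection, and let $\Delta$ be an effective
$\Q$-divisor of degree $\mu$ on $Y$. Let $Z$ be an irreducible component of
$\Nklt(Y, \Delta)$ of codimension $q$ in $Y$. If $\dim Z>q$, then $\mu\geq q$.
\end{proposition}

\begin{proof}
Assume that $\mu<q$. Set $k:=\dim Z$, write $\omega_Y\simeq\sO_Y(-r)$, and let $W$ be the
subscheme defined by $\sJ(Y, \Delta)$. Let $d_j$ be the degrees of the equations of $Y$.
Since $Y$ is smooth, their Jacobian matrix gives an exact sequence of vector bundles
\[
0\to\sM\to\sV\to\sN\to 0,\qquad
\sV:=\sO_Y^{\oplus N+1},\quad\sN:=\bigoplus_j\sO_Y(d_j-1).
\]
The Euler sequence gives a surjection $\sM(1)\to T_Y$. Hence there is a surjection
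\begin{equation}\label{surj_eq}
\textstyle(\bigwedge^q\sM)(q-r)\to\bigwedge^qT_Y\otimes\omega_Y\simeq\Omega_Y^k.
\end{equation}
Set $\sG:=(\bigwedge^q\sM)(q-r)\otimes\sO_W$. We show that $H^k(Y, \sG)$ is both zero and
nonzero.

Consider the exact sequence of vector bundles
\[
\textstyle 0\to\bigwedge^q\sM\to\bigwedge^q\sV\to\bigwedge^{q-1}\sV\otimes\sN\to\cdots
\to\Sym^q\sN\to 0.
\]
It is locally split, so it stays exact after tensoring with $\sO_W(q-r)$. We get an exact
sequence
\[
0\to\sG\to\sG^0\to\cdots\to\sG^q\to 0,
\]
in which each $\sG^i$ is a direct sum of sheaves $\sO_W(j)$ with $j\geq q-r>\mu-r$. For
$0\leq i\leq q$ we have $0<k-i<\dim Y$. Thus $H^{k-i}(Y, \sG^i)=0$ by
Lemma \ref{nadel_lem}. It follows that $H^k(Y, \sG)=0$.

Next, let $\omega_Z:=\mathcal{E}xt^q_Y(\sO_Z, \omega_Y)$ be the dualizing sheaf of $Z$,
and let $\eta$ be the generic point of $Z$. Take a resolution $\pi\colon\tilde{Z}\to Z$.
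By \eqref{surj_eq}, pullback of forms and the trace map, we get a homomorphism
\[
\varphi\colon\sG\to\Omega_Y^k|_Z\to\pi_*\omega_{\tilde{Z}}\to\omega_Z
\]
which is surjective at $\eta$. The sheaves $\mathcal{E}xt^i_Y(\omega_Z, \omega_Y)$ vanish
for $i<q$. Hence, as in \cite[III, Lemma 7.4]{Har},
\[
\Ext^q_Y(\omega_Z, \omega_Y)=H^0\bigl(Y, \mathcal{E}xt^q_Y(\omega_Z, \omega_Y)\bigr)
=\Hom_Z(\omega_Z, \omega_Z).
\]
Let $\tau$ be the class which corresponds to the identity. Its germ at $\eta$ is nonzero.
Since $Z$ is a component of $W$, the module $\sG_\eta$ has finite length over the
$q$-dimensional regular local ring $\sO_{Y, \eta}$. The functor
$\Ext^q(-, \omega_{Y, \eta})$ is exact on modules of finite length, so it takes the
surjection $\varphi_\eta$ to an injection. Therefore
$\varphi^*\tau\in\Ext^q_Y(\sG, \omega_Y)$ has nonzero germ at $\eta$. By Serre duality,
$H^k(Y, \sG)\neq 0$. This is a contradiction.
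\end{proof}

For small $q$, the bound $\mu\geq q$ is too weak for us. For basis type divisors it can
be improved to a bound which is linear in the dimension.

\begin{proposition}\label{third_prop}
Let $X$ be a Fano complete intersection of dimension $n$ with isolated singularities.
Let $F$ be a prime divisor over $X$ whose center has codimension $q$ with $2q+2\leq n$.
Then
\[
A_X(F)\geq\frac{n+1}{3}S(F).
\]
\end{proposition}

\begin{proof}
Assume the contrary. Take a counterexample $F$ with $q$ minimal, and let $Z$ be its
center. Choose a rational number $\mu$ with $A_X(F)/S(F)<\mu<(n+1)/3$. Since
$(2q+1)/3\leq q$, we can choose $\varepsilon>0$ such that
\begin{gather}
(1-\varepsilon)\mu S(F)>A_X(F),\qquad(1+\varepsilon)\mu<\frac{n+1}{3},\label{eps1_eq}\\
\mu\Bigl(\frac{2q+1}{n+1}+\varepsilon\Bigr)<q.\label{eps2_eq}
\end{gather}

Set $b:=n-2q-1$, so that $1\leq b<\dim Z$. Take general linear forms $x_0,\dots,x_n$.
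Then $\Lambda:=X\cap\{x_0=\dots=x_b=0\}$ is smooth of dimension $2q$, and $Z$ dominates
$\A^b$ under the morphism
\[
p:=\Bigl(\frac{x_1}{x_0},\dots,\frac{x_b}{x_0}\Bigr)\colon X\setminus\{x_0=0\}\to\A^b.
\]
Take $g$, $M$, $j$ and $D$ as in Lemma \ref{basis_lem}. By the first inequality in
\eqref{eps1_eq}, we have $Z\subset\Nklt(X, \mu D)$. If the center of a prime divisor $G$
over $X$ strictly contains $Z$, then the minimality of $q$ and the second inequality in
\eqref{eps1_eq} give $\ord_G(\mu D)<A_X(G)$. So $Z$ is an irreducible component of
$\Nklt(X, \mu D)$.

With $D$ now fixed, take a general point $a=(a_1,\dots,a_b)\in\A^b$ and set
\[
Y:=X\cap\{x_1=a_1x_0,\dots,x_b=a_bx_0\}.
\]
This is a complete intersection of dimension $2q+1$. It is smooth along $\Lambda$,
because $\Lambda=\DIV(x_0|_Y)$ is a smooth Cartier divisor on $Y$. The complement
$Y\setminus\Lambda=p^{-1}(a)$ misses the finite set $\Sing X$, and it is smooth by generic
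smoothness. Hence $Y$ is smooth and irreducible.

Since $a$ is general, $g|_Y\neq 0$. Since $g\in(x_0,\dots,x_b)^j$, the section $g|_Y$ is
divisible by $x_0^j$. Thus
\[
\Delta:=\mu\Bigl(D|_Y-\frac{j}{M}\Lambda\Bigr)
\]
is effective. By Lemma \ref{basis_lem} \eqref{basis3} and \eqref{eps2_eq}, its degree
is less than $q$.

Multiplier ideals commute with restriction to a general fiber
\cite[Theorem 9.5.35]{L2}. So $\Nklt(Y, \Delta)$ and $\Nklt(X, \mu D)\cap Y$ coincide
outside $\Lambda$. The set $Z\cap p^{-1}(a)$ is nonempty and has pure dimension
$\dim Z-b=q+1$. As $a$ is general, none of its components lies in another component of
$\Nklt(X, \mu D)$. Hence $\Nklt(Y, \Delta)$ has an irreducible component of dimension
$q+1$ and codimension $q$. This contradicts Proposition \ref{center_prop}.
\end{proof}

\section{Divisors over the smooth locus}\label{smooth_section}

We now verify the hypothesis of Theorem \ref{point_thm}.

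\begin{proposition}\label{smooth_prop}
Let $X\subset\pr^N$ be a Fano complete intersection of dimension $n\geq 50$ with isolated
singularities. Let $F$ be a prime divisor over $X$ whose center is not a singular point
of $X$. Then
\[
A_X(F)\geq\frac{n+1}{25}S(F).
\]
\end{proposition}

\begin{proof}
Fix a closed point $x$ in the center of $F$ at which $X$ is smooth. Set $d:=\deg X$ and
\[
q:=\Bigl\lfloor\frac{n}{2}\Bigr\rfloor,\qquad k:=n-q,\qquad
t:=\Bigl\lfloor\frac{n+1}{3}\Bigr\rfloor+k+1.
\]
Take $\mu\in\Q_{>0}$ and $\varepsilon>0$ with $(1+\varepsilon)\mu<(n+1)/3$. Take $D$
satisfying \eqref{basis1} and \eqref{basis2} of Lemma \ref{basis_lem}. Let $W$ be the
subscheme defined by $\sJ:=\sJ(X, \mu D)$. By Proposition \ref{third_prop}, the
codimension $q'$ of any component of $W$ satisfies $2q'+2>n$, that is, $q'\geq q$.
Hence $\dim W\leq k$.

\begin{claim}\label{reg_claim}
The sheaf $\sJ(t)$ is globally generated.
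\end{claim}

\begin{proof}[Proof of Claim \ref{reg_claim}]
It suffices to show that the ideal sheaf $\sI_W\subset\sO_{\pr^N}$ is $t$-regular in the
sense of Castelnuovo and Mumford. We have $H^i(\pr^N, \sO(t-i))=0$ for all $i>0$. So we
need that $H^0(\pr^N, \sO(t-1))\to H^0(W, \sO_W(t-1))$ is surjective and that
$H^{i-1}(W, \sO_W(t-i))=0$ for $2\leq i\leq k+1$. Since $r\geq 1$, we have
\[
t-i\geq\Bigl\lfloor\frac{n+1}{3}\Bigr\rfloor>\mu-r
\]
for $1\leq i\leq k+1$. Thus both statements follow from Lemma \ref{nadel_lem}.
\end{proof}

We show that
\begin{equation}\label{lct_eq}
\frac{1}{\lct_x(\sJ)}\leq\frac{t}{q}\cdot d^{1/q}.
\end{equation}
We may assume that $x\in W$. Intersect $X$ with $k$ general hyperplanes through $x$, and
let $Y$ be the component containing $x$. Then $Y$ has dimension $q$ and degree at most
$d$, it is smooth at $x$, and $\sJ\cdot\sO_{Y, x}$ is $\fm_x$-primary. The log canonical
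threshold does not increase under restriction to a smooth subvariety (see
\cite[\S 9.5]{L2}). Hence \eqref{lct_eq} follows from Claim \ref{reg_claim} and
Lemma \ref{bezout_lem} applied to $Y$.

Since $d_j\leq 2^{d_j-1}$ and $\sum_j(d_j-1)=n+1-r\leq n$, we have $d\leq 2^n$. Moreover,
$q\geq(n-1)/2$ and $t\leq(5n+11)/6$. For $n\geq 50$ we get
\[
\frac{t}{q}\leq\frac{5n+11}{3n-3}\leq\frac{261}{147}<1.776,\qquad
d^{1/q}\leq 2^{100/49}<4.12.
\]
So the right-hand side of \eqref{lct_eq} is less than $22/3$. By \eqref{mult_eq},
\[
(1-\varepsilon)\mu S(F)\leq\frac{25}{3}A_X(F).
\]
Let $\varepsilon\to 0$, and then let $\mu\to(n+1)/3$.
\end{proof}

\section{Local volumes and K-stability}\label{proof_section}

\begin{proof}[Proof of Theorem \ref{delta_thm}]
The left inequality is a restatement of \eqref{FL_eq}. For the right one, we have to show
that
\begin{equation}\label{goal_eq}
\frac{n+1}{n}\cdot\ell\cdot S(F)\leq A_X(F)\Bigl(1+\frac{\ell-r'}{\nu(X)}\Bigr)
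\end{equation}
for every prime divisor $F$ over $X$. If the center of $F$ is not a singular point, then
Proposition \ref{smooth_prop} and $\ell\leq n/25$ show that the left-hand side is at most
$A_X(F)$. This proves \eqref{goal_eq} for such $F$. It also shows that the hypothesis of
Theorem \ref{point_thm} holds at every closed point. If the center of $F$ is a singular
point $x$, then \eqref{goal_eq} follows from Theorem \ref{point_thm}, since
$\max\{\ell-r+1, 0\}=\ell-r'$ and $\nu(x)\geq\nu(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We have $\ell\geq 2r\geq 2$ and $r'=r-1$. Assume that $X$ is not uniformly K-stable, so
that $\delta(X)\leq 1$. Set
\[
\delta':=\frac{n}{n+1}\delta(X, H)<r\delta(X)\leq r.
\]
Theorem \ref{delta_thm} says that $\ell/\delta'\leq 1+(\ell-r+1)/\nu(X)$. Hence
\[
\nu(X)\leq\delta'\cdot\frac{\ell-r+1}{\ell-\delta'}
<r\delta(X)\Bigl(1+\frac{1}{\ell-r}\Bigr).
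\]
Taking $n$-th powers and multiplying by $H^n$, we get
\begin{equation}\label{final_eq}
\hvol(X)<\Bigl(1+\frac{1}{\ell-r}\Bigr)^n\delta(X)^n\cdot(-K_X)^n.
\end{equation}
We have $\ell-r\geq\ell/2$ and $n<25(\ell+1)\leq 75\ell/2$. Thus $n/(\ell-r)<75$, and the
first factor on the right of \eqref{final_eq} is less than $e^{75}$. Together with
\eqref{FL_eq}, this proves \eqref{mainthm2}. Since $\delta(X)\leq 1$, it also gives
$\hvol(X)<e^{75}(-K_X)^n$, which proves \eqref{mainthm1}.
\end{proof}

\begin{example}\label{cone_ex}
Let $n\geq 50$ and $2\leq r\leq\ell+1$. Let $X$ be the projective cone over a smooth Fano
complete intersection of dimension $n-1$ and index $r-1$. Then $X$ is a Fano complete
intersection of index $r$ which is smooth outside its vertex $x$. We have
$\lct_x(\fm_x)=r-1$ and $\mult(\fm_x)=\deg X$, so $\nu(X)\leq r-1=r'$. Hence both
inequalities in Theorem \ref{delta_thm} are equalities, and
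\[
\hvol(x, X)=(r-1)^n\deg X,\qquad\delta(X)=\frac{(n+1)(r-1)}{nr}.
\]
\end{example}

\begin{proof}[Proof of Corollary \ref{vol_cor}]
Multiplying the inequalities of Theorem \ref{delta_thm} by $\nu(X)$, we get
\[
1\leq\frac{n+1}{n}\cdot\frac{\nu(X)}{\delta(X, H)}\leq 1+\frac{\nu(X)-r'}{\ell}.
\]
This gives \eqref{vol_cor1}. It also gives $\nu(X)\geq r'$, which is the inequality in
\eqref{vol_cor2}. Sharpness follows from Example \ref{cone_ex}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ord_cor}]
We have $\ell\geq 4r$. Let $x\in X$ be a singular point, and let $o\in C$ be its tangent
cone. The projective closure of $C$ is an $n$-dimensional Fano complete intersection of
index at least $3r+1$ with an isolated singularity. Thus $\hvol(o, C)\geq(3r)^n$ by
Corollary \ref{vol_cor} \eqref{vol_cor2}. The deformation of $x\in X$ to $o\in C$ is a
flat family of Gorenstein klt singularities, and local volumes are lower semicontinuous
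in such families by \cite[Theorem 1]{BL}. Hence $\hvol(x, X)\geq(3r)^n$. The same bound
holds at smooth points.

On the other hand, $(-K_X)^n=r^n\deg X\leq(2r)^n$. If $X$ were not uniformly K-stable,
then \eqref{final_eq} would give
\[
3r<\Bigl(1+\frac{1}{\ell-r}\Bigr)\cdot 2r\leq\frac{8r}{3},
\]
which is absurd.
\end{proof}

\end{document}
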